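\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\HH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Bethe ansatz solutions and Kazhdan--Lusztig basis]
{Bethe ansatz solutions of the affine KZ and boundary rational qKZ equations
and the Kazhdan--Lusztig basis}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For an arbitrary root system we prove that the Bethe ansatz solutions of the affine KZ
equation on the unitary locus are Borel summable.
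Their sums form the Kazhdan--Lusztig basis of the monodromy representation and solve
the compatible rational qKZ equation.
The Stokes matrix is given by structure constants of the affine Hecke algebra.
In type $(C_n^\vee,C_n)$ we obtain a complete set of solutions, in every rank,
to Takeyama's system for the qKZ equation with boundary reflection.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we identify the exact solutions that lie behind the Bethe ansatz for the
boundary rational qKZ equation and its compatible differential equations.
They are given by the Kazhdan--Lusztig basis of an affine Hecke algebra.

The system in question, for a function with values in $(\C^{2N})^{\otimes n}$, is
\begin{align}\label{eq:T}
\begin{split}
f(x\,|\dots,y_m-c,\dots)&=Q_m(x\,|\,y)\,f(x\,|\,y)\qquad(1\le m\le n),\\
\Bigl(cx_a\frac{\partial}{\partial x_a}+L_a(x\,|\,y)\Bigr)f(x\,|\,y)&=0
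\qquad(1\le a\le N).
\end{split}
\end{align}
Here $Q_m$ is a product of rational $R$-matrices with parameter $k$ and of two
non-commuting $K$-matrices with parameters $\alpha,\beta$.
Takeyama \cite{Ta} found the operators $L_a$ and proved compatibility.
He solved the system on a $2n$-dimensional subspace, for $\alpha=\beta=k/2$ and
$x=(x_1,1,\dots,1)$.
For $N=n$ the system contains the affine KZ equation of type $(C_n^\vee,C_n)$.
That equation and its difference companion exist for every root system \cite{C2},
and we work in this generality.

Put $\kappa=-1/c$. As $\kappa\to\infty$ the equations become an eigenvalue problem
for commuting operators. An eigenvector $b_0$ is the first term of a formal solution
\begin{align}\label{eq:formal}
e^{\kappa S}\,(b_0+b_1\kappa^{-1}+b_2\kappa^{-2}+\cdots),
\end{align}
which we call a Bethe ansatz solution.
For the KZ and qKZ equations such series were obtained from integral formulas by
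Reshetikhin, Tarasov and Varchenko \cite{RV,TV}.
They need not converge, and an expansion along a ray does not single out a solution.
One therefore asks whether \eqref{eq:formal} has a canonical sum, and which solution
the sum is.

We answer both questions when $x$ lies in the compact torus and $y$ is purely imaginary.
Let $\psi$ be the solution given by Opdam's hypergeometric function.
Continue it to the alcoves of the dominant chamber, and combine the branches with
Kazhdan--Lusztig polynomials:
\[
\psi_u=\sum_{u'\le u}p_{u'w_0,\,uw_0}(v)\,T_{u'}\psi,\qquad v=e^{-i\pi\kappa}.
\]
We prove that the $\psi_u$ attached to the fundamental box are the Borel sums of a
complete set of Bethe ansatz solutions.
The matrix comparing the sums in the directions $\kappa>0$ and $\kappa<0$ is made of
structure constants of the Kazhdan--Lusztig basis (see Theorem \ref{thm:main}).
The result holds for unequal parameters, for singular $y$, and on every face of the
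alcove. The faces give \eqref{eq:T} for all $N$ and $n$ (Theorem \ref{thm:boundary}).

Relations between Bethe vectors and canonical bases go back to Varchenko \cite{V}, and to
Frenkel, Kirillov and Varchenko \cite{FKV}, who treated $\mathfrak{sl}_2$ by means of
integrals. Crystal structures on Bethe eigenlines are constructed in \cite{HKRW}.
Xu \cite[Conjecture 1.3]{Xu} conjectured, for $\mathfrak{gl}_n$, that a canonical basis
has such eigenlines as its leading asymptotics.
Our theorem concerns the basis itself and all orders of the expansion.
For equal parameters it is an analogue for the Springer resolution of the conjectures of
Dubrovin and Galkin--Golyshev--Iritani \cite{D,GGI}; see Remark \ref{rem:geom}.
A version of those conjectures with a compatible qKZ equation is known for projective
spaces \cite{CV}.
For the boundary qKZ equation, Reshetikhin, Stokman and Vlaar \cite{RSV} gave a basis of
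solutions for quantum affine $\mathfrak{sl}_2$ with diagonal $K$-matrices.

The proof uses no integral formula.
For imaginary $\kappa$ the connection is unitary, and the $\psi_u$ are orthonormal up to
an exponentially small error.
Hence they solve a Riemann--Hilbert problem in $\kappa$ with an exponentially small jump.
We show that its solution is bounded when $y$ is large, using a determinant formula that
comes from the difference equations.
Cauchy's formula then turns boundedness into an identity that is analytic in $(x,y)$ and
so holds everywhere.
The parameters are assumed positive throughout; for \eqref{eq:T} this means $k>0$ and
$\alpha\ge\beta>0$.

Section \ref{sec:system} introduces the system for a general root system.
In Section \ref{sec:KL} we define the $\psi_u$ and compute their Gram matrix and
determinant. Section \ref{sec:Borel} contains the main theorem, and Section
\ref{sec:boundary} applies it to \eqref{eq:T}.

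\section{The compatible system}\label{sec:system}

\subsection{Differential and difference equations}

Let $R$ be a reduced irreducible root system in an $n$-dimensional Euclidean space $\fa$.
We write $W$ for its Weyl group, $w_0$ for the longest element, $R_+$ for the positive
roots and $\gamma_1,\dots,\gamma_n$ for the simple roots. Set
\[
\gamma^\vee=\frac{2\gamma}{(\gamma,\gamma)},\qquad
\rho=\frac12\sum_{\gamma\in R_+}\gamma^\vee,\qquad
P=\{\mu\in\fa\mid(\gamma,\mu)\in\Z\ \text{for all }\gamma\in R\}.
\]
Fix $W$-invariant numbers $k_\gamma>0$ and $k'_\gamma$.
We require $k'_\gamma=0$, except for the short roots of $B_n$, where we allow
$0\le k'_\gamma<k_\gamma$.

Let $M=\C W$, with orthonormal basis $\{e_w\}$ and with $W$ acting from the left.
For $\eta,\theta,\nu\in\fa_\C$ define $H_\eta=H_\eta(\theta,\nu)$ by
\begin{align}\label{eq:H}
\begin{split}
H_\eta e_w=(\eta,w\nu)e_w+\pi\sum_{\gamma\in R_+}(\gamma,\eta)
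\bigl\{&k_\gamma\cot\pi(\gamma,\theta)-k'_\gamma\tan\pi(\gamma,\theta)\\
&-i(k_\gamma+k'_\gamma)\operatorname{sgn}(w^{-1}\gamma)\bigr\}e_{s_\gamma w}.
\end{split}
\end{align}
It is Hermitian for real $\eta,\theta,\nu$, and
$H_{w\eta}(w\theta+\mu,\nu)=wH_\eta(\theta,\nu)w^{-1}$ for $w\in W$, $\mu\in P$.
The \emph{affine KZ equation} is
\begin{align}\label{eq:KZ}
\partial_\eta f=\kappa H_\eta(\theta,\nu)f\qquad(\eta\in\fa),
\end{align}
where $\partial_\eta$ differentiates in $\theta$.
It is integrable, and the $H_\eta$ commute \cite{C2}.

Put $\lambda=\kappa\nu/2\pi i$, and let $\varphi$ be the dominant short root. Set
\begin{align*}
l_j(\lambda)&=(\gamma_j^\vee,\lambda),& m_j&=k_{\gamma_j}+k'_{\gamma_j},&
(\varrho_jf)_w&=f_{ws_{\gamma_j}}\qquad(1\le j\le n),\\
l_0(\lambda)&=1-(\varphi^\vee,\lambda),& m_0&=k_\varphi-k'_\varphi,&
(\varrho_0f)_w&=e^{2\pi i(w\varphi,\theta)}f_{ws_\varphi}.
\end{align*}
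The reflections $\check s_j$ in the hyperplanes $l_j=0$ generate $W\ltimes\Z R$.
The difference equations are
\begin{align}\label{eq:qKZ}
f(\check s_j\lambda)=\frac{l_j(\lambda)\varrho_j+\kappa m_j}{l_j(\lambda)+\kappa m_j}\,
f(\lambda)\qquad(0\le j\le n).
\end{align}
Composing them gives the \emph{rational qKZ equation}
$f(\lambda+\mu)=Q_\mu f(\lambda)$ for $\mu\in\Z R$.
For fixed real $\theta,\nu$ the matrix $Q_\mu$ has an invertible limit $Q_\mu^\infty$ as
$\kappa\to\infty$.

The next lemma uses the cyclic vector argument of \cite{MTV}.

\begin{lem}\label{lem:simple}
If $\theta,\nu$ are real and $\theta$ is not a pole, the $H_\eta$ have simple joint
spectrum.
\end{lem}

\begin{proof}
Put $y=\nu/2\pi i$ and
\begin{align}\label{eq:y}
Y_\eta e_w=(\eta,wy)e_w+\sum_{\gamma>0,\ w^{-1}\gamma<0}
(k_\gamma+k'_\gamma)(\gamma,\eta)e_{s_\gamma w}.
\end{align}
Together with $W$ these operators make $M$ a principal series module of the graded Hecke
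algebra. It is irreducible, because $(\gamma^\vee,y)\ne\pm(k_\gamma+k'_\gamma)$ for all
$\gamma$ \cite{KR}.
Since $H_\eta-2\pi iY_\eta\in\C W$, the PBW theorem shows that $\sum_we_w$ is cyclic for
the commuting Hermitian operators $H_\eta$.
\end{proof}

\subsection{Opdam's solution}

Write $x^\gamma=e^{2\pi i(\gamma,\theta)}$. The Cherednik operators are
\[
\frac{\partial_\eta}{2\pi i}+\kappa\sum_{\gamma\in R_+}(\gamma,\eta)
\Bigl\{\Bigl(\frac{k_\gamma}{1-x^{-\gamma}}+\frac{k'_\gamma}{1+x^{-\gamma}}\Bigr)
(1-s_\gamma)-\frac{k_\gamma+k'_\gamma}2\Bigr\}.
\]
By Opdam's theorem \cite{O1} they have a unique joint eigenfunction $G_\lambda(\theta)$
with eigenvalues $(\eta,\lambda)$ that is holomorphic near $0$ and equals $1$ there.
It is entire in $\lambda$, and holomorphic in $\kappa$ on a neighbourhood of
$\Re\kappa\ge0$. Cherednik's intertwiners \cite{C1,O2} give
\[
(l_j(\lambda)+\kappa m_j)\,G_{\check s_j\lambda}
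=(l_j(\lambda)s_j+\kappa m_j)\,G_\lambda,
\]
where $s_j=s_{\gamma_j}$ for $j\ge1$ and $s_0=x^\varphi s_\varphi$. Set
\begin{gather*}
g(\theta)=|W|^{-1/2}\sum_{w\in W}G_\lambda(w^{-1}\theta)e_w,\qquad
\psi=\delta^\kappa g,\\
\delta(\theta)=\prod_{\gamma\in R_+}
(\sin\pi(\gamma,\theta))^{k_\gamma}(\cos\pi(\gamma,\theta))^{k'_\gamma}.
\end{gather*}
The $e_1$-component of \eqref{eq:KZ} for $\psi$ is the eigenvalue equation for $G_\lambda$,
and the other components follow by equivariance.
Thus $\psi$ solves \eqref{eq:KZ} and \eqref{eq:qKZ}.

\section{The Kazhdan--Lusztig basis of solutions}\label{sec:KL}

\subsection{Monodromy}

The \emph{walls} are the hyperplanes $(\gamma,\theta)\in\Z$, with weight $k_\gamma$, and,
if $k'_\gamma>0$, the hyperplanes $(\gamma,\theta)\in\frac12+\Z$, with weight $k'_\gamma$.
Let $A$ be the alcove in the dominant chamber whose closure contains $0$.
The group $W_e=W\ltimes P$ is an extended Coxeter group.
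Its simple reflections $s$ are those in the walls of $A$, and $k(s)$ denotes the weight of
the wall. We write $t_\mu$ for a translation and $\bar u$ for the linear part of
$u\in W_e$.

Let $\HH$ be the Hecke algebra of $W_e$ over $\Z[v^t\mid t\in\R]$, with standard basis
$T_u$ and relations $(T_s-v^{k(s)})(T_s+v^{-k(s)})=0$.
Let $\flat$ be the anti-involution $T_u\mapsto T_{u^{-1}}$.
The elements $X^\mu=T_{t_{-\mu}}$, for $\mu$ in the set $P_+$ of dominant elements of $P$,
extend to a homomorphism $\mu\mapsto X^\mu$ on $P$.
By Bernstein's theorem the $W$-invariant Laurent polynomials $\chi(X)$ are central.

For a solution $f$ of \eqref{eq:KZ} on $A$, put
\[
(T_uf)(\theta)=\bar u\,f(u^{-1}\theta).
\]
Here $f$ is continued along a minimal gallery from $A$ to $u^{-1}A$.
At each wall, the affine function that vanishes on it and is positive on $A$ passes through
the lower half plane.
If $u^{-1}A$ is dominant, this is continuation through the tube where
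$\Im(\gamma,\theta)>0$ for all $\gamma\in R_+$.

\begin{lem}\label{lem:mono}
{\rm(1)} These operators define an action of $\HH$ with $v^t=e^{-i\pi\kappa t}$.

{\rm(2)} If $\kappa\in i\R$ and $\nu$ is real, then $\langle f(\theta),f'(\theta)\rangle$
is constant on $A$ for any two solutions, and the adjoint of $T_u$ is $T_{u^{-1}}$.

{\rm(3)} The joint eigenvalues of the $X^\mu$ are $e^{\kappa(\mu,w\nu)}$, $w\in W$.
A $W$-invariant $\chi(X)$ acts as the scalar $\chi(e^{\kappa\nu})$.
\end{lem}

\begin{proof}
The braid relations are the usual homotopies of paths.
The residue of \eqref{eq:KZ} along the wall $a=0$ of $s$ is $\kappa k(s)\bar s$.
Let $\kappa\in i\R\setminus\{0\}$.
Near a generic point of this wall, every solution is a sum of two solutions
$a^{\pm\kappa k(s)}f_\pm$, with $f_\pm$ holomorphic and $\bar sf_\pm=\pm f_\pm$ on the wall.
On them $T_s$ acts by $\pm v^{\pm k(s)}$.
This proves (1) for such $\kappa$, and hence for all $\kappa$.

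In (2) the pairing is constant because $\kappa H_\eta$ is skew-Hermitian.
Letting $a\to0$ shows that the two eigenspaces of $T_s$ are orthogonal.
The eigenvalues are real, so $T_s$ is self-adjoint.
Elements of length zero act unitarily.

As $r\to+\infty$, the matrix $H_\eta(\theta+ir\rho,\nu)$ tends to a constant matrix,
triangular for the Bruhat order, with diagonal entries $(\eta,w\nu)$.
Computing $X^\mu$ by transport from $\theta+ir\rho$ to $\theta+\mu+ir\rho$ gives its
eigenvalues. For generic $\kappa\nu$ the joint eigenvalues are distinct, so $\chi(X)$ is
the stated scalar. The general case follows by continuity.
\end{proof}

\subsection{The solutions and their Gram matrix}

Let $C_w=\sum_{w'\le w}p_{w',w}(v)T_{w'}$ be the Kazhdan--Lusztig basis \cite{L3}.
It is bar invariant, $p_{w,w}=1$, and the other $p_{w',w}$ involve only negative powers
of $v$. If $sw<w$, then $T_sC_w=v^{k(s)}C_w$. We have
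\[
C_{w_0}^2=D(v)C_{w_0},\qquad D(v)=\sum_{w\in W}v^{2k(w)-k(w_0)},
\]
where $k(w)$ is the sum of the weights in a reduced word.

Let $W_e^+$ be the set of $u$ such that $u^{-1}A$ is dominant.
These are the shortest elements of the cosets $uW$.
Let $B\subset W_e^+$ be the set of $u$ such that $u^{-1}A$ lies in the box
\[
\{\theta\in\fa\mid 0<(\gamma_j,\theta)<1\ \ (1\le j\le n)\}.
\]
The box is a fundamental domain for $P$.
Hence $u\mapsto\bar u$ is a bijection $B\to W$, and each element of $W_e^+$ is uniquely of
the form $ut_{-\mu}$ with $u\in B$ and $\mu\in P_+$.

Let $\chi_\mu$ be the Weyl character of highest weight $\mu\in P_+$ for the root system
$R^\vee$. We use the factorization theorem for the lowest two-sided cell:
\begin{align}\label{eq:factor}
\chi_\mu(X)\,C_{uw_0}=C_{ut_{-\mu}w_0}\qquad(u\in B,\ \mu\in P_+).
\end{align}
For $u=1$ it is due to Lusztig \cite{L1} and, with unequal parameters, to Knop \cite{Kn}.
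For general $u$ see \cite{Xi,Bl} for equal parameters and \cite{Gu,Xie} for unequal ones.

Since $g$ is holomorphic and $W$-equivariant near $0$, we have $T_s\psi=v^{k(s)}\psi$ for
the simple reflections of $W$.
So $hC_{w_0}\mapsto h\psi$ is a well-defined $\HH$-linear map on $\HH C_{w_0}$.

\begin{defn}
For $u\in B$ let $\psi_u$ be the image of $C_{uw_0}$, that is,
\begin{align}\label{eq:psi}
\psi_u(\theta)=\sum_{u'\in W_e^+,\ u'\le u}p_{u'w_0,\,uw_0}(v)\;
\bar u'\,\psi(u'^{-1}\theta+i0\rho).
\end{align}
We denote by $\Psi$ the square matrix with columns $\psi_u$.
\end{defn}

The matrices $\varrho_j$ are holomorphic and $W_e$-equivariant, so they commute with the
monodromy. Hence each $\psi_u$ solves both \eqref{eq:KZ} and \eqref{eq:qKZ}.
It is entire in $\nu$, and holomorphic in $\kappa$ near $\Re\kappa\ge0$.

The product $C_{uw_0}^\flat C_{u'w_0}$ is a combination of the $C_w$ with $w$ longest in
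$WwW$. By \eqref{eq:factor} we may therefore write
\[
C_{uw_0}^\flat C_{u'w_0}=\sum_{\mu\in P_+}h^\mu_{uu'}(v)\,\chi_\mu(X)C_{w_0}.
\]
The $h^\mu_{uu'}$ are structure constants of the Kazhdan--Lusztig basis. Set
\begin{align}\label{eq:J}
J_{uu'}=\frac1{D(v)}\sum_{\mu}h^\mu_{uu'}(v)\,\chi_\mu(e^{\kappa\nu})
\qquad(u,u'\in B).
\end{align}

\begin{prop}\label{prop:gram}
For $\kappa\in i\R$ and real $\nu$ we have $\Psi^*\Psi=J$, and $J$ is bounded there.
There are constants $C,d>0$ such that, for all complex $\nu$ and $|\Im\kappa|\ge C$,
\begin{align}\label{eq:Jest}
\|J-1\|\le C\exp\bigl(-d|\Im\kappa|+C|\Re(\kappa\nu)|\bigr).
\end{align}
\end{prop}

\begin{proof}
For $\kappa\in i\R$ and real $\nu$ we have $\|\psi\|=\|g(0)\|=1$, $D(v)>0$ and
$\psi_u=D^{-1}C_{uw_0}\psi$. So Lemma \ref{lem:mono} gives $\Psi^*\Psi=J$.

Let $\tau$ be the coefficient of $T_1$. Then $\tau(C_w^\flat C_{w'})$ equals
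$\delta_{ww'}$ plus negative powers of $v$. By \eqref{eq:factor}, for $\mu'\in P_+$,
\begin{align*}
\tau\bigl(C_{ut_{-\mu'}w_0}^\flat C_{u'w_0}\bigr)
&=\tau\bigl(\chi_{\mu'}(X)^\flat C_{uw_0}^\flat C_{u'w_0}\bigr)\\
&=\sum_\mu\frac{h^\mu_{uu'}}{D}\,\tau\bigl(C_{t_{-\mu'}w_0}^\flat C_{t_{-\mu}w_0}\bigr).
\end{align*}
Let $\mu'$ run over a finite set that contains $0$ and all $\mu$ with $h^\mu_{uu'}\ne0$.
Solving this linear system gives
\[
h^\mu_{uu'}/D=\delta_{uu'}\delta_{\mu0}+O(|v|^{-\epsilon})\qquad(|v|\to\infty)
\]
for some $\epsilon>0$.
Both $h^\mu_{uu'}$ and $D$ are invariant under $v\mapsto v^{-1}$, so the corresponding
estimate holds as $|v|\to0$. The remaining claims follow.
\end{proof}

\subsection{The determinant}

For $\xi,\nu\in\fa$ put $h(\xi,\nu)=\max_{w\in W}(\xi,w\nu)$.
This is $(\xi,\nu)$ when both are dominant.

\begin{lem}\label{lem:growth}
For $\theta$ in a compact subset of $A$, all $\nu\in\fa_\C$ and $u\in B$, we have
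\begin{align}
\|\psi_u\|&\le C\exp\bigl(C|\kappa|(1+|\nu|)\bigr)&&(\Re\kappa\ge0),\label{eq:type}\\
\|\psi_u\|&\le C\exp\kappa\bigl(h(u^{-1}\theta,\Re\nu)+C+C|\Im\nu|\bigr)&&(\kappa>0).
\label{eq:upper}
\end{align}
\end{lem}

\begin{proof}
Take a term of \eqref{eq:psi}, and put $\xi=u'^{-1}\theta$ and $\zeta=\xi+i\rho$.
Along the ray $r\zeta$, $0<r\le1$,
\[
\frac{dg}{dr}=\kappa\Bigl(\operatorname{diag}\bigl((\zeta,w\nu)\bigr)
+\frac1r\sum_{\gamma\in R_+}k_\gamma(s_\gamma-1)+O(1)\Bigr)g,
\]
where $O(1)$ is independent of $\kappa$ and $\nu$.
On the segment from $\zeta$ to $\xi$ the matrix in parentheses is replaced by
$\operatorname{diag}(-i(\rho,w\nu))+O(1)$.
Since $s_\gamma-1\le0$ and $\Re\kappa\ge0$, the singular term does not increase $\|g\|$.
Gronwall's inequality gives \eqref{eq:type}.
For $\kappa>0$ only the Hermitian part of the matrix matters and $|v|=1$.
This gives \eqref{eq:upper} for the chosen term, with $u'$ in place of $u$.

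It remains to see that $h(u'^{-1}\theta,\cdot)\le h(u^{-1}\theta,\cdot)$ when $u'\le u$.
A step down in the Bruhat order reflects a point $\xi$ in a wall $(\gamma,\cdot)=m$ that
separates it from $A$.
Choosing the sign of $\gamma$, we have $(\gamma,\xi)>m\ge0$.
The reflected point then lies on the segment $[\xi,s_\gamma\xi]$.
The claim follows because $h$ is convex and $W$-invariant in $\xi$.
\end{proof}

We also need the identity
\begin{align}\label{eq:bary}
\sum_{u\in B}u^{-1}\theta=\frac{|W|}2\,\rho .
\end{align}
The left side is independent of $\theta$, since $\sum_{w\in W}w=0$ on $\fa$.
At the barycentre of $A$ it is $|W|$ times the barycentre $\rho/2$ of the box.

For $\gamma\in R_+$ put $a=(\gamma^\vee,\lambda)$ and
$K_\pm=\kappa(k_\gamma\pm k'_\gamma)$. Define
\[
\Xi_\gamma=\Gamma\Bigl(\frac{K_++a}2\Bigr)\Gamma\Bigl(\frac{2+K_+-a}2\Bigr)
\Gamma\Bigl(\frac{1+K_-+a}2\Bigr)\Gamma\Bigl(\frac{1+K_--a}2\Bigr)
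\]
and $\Xi=\prod_{\gamma\in R_+}\Xi_\gamma$.

\begin{prop}\label{prop:det}
For $\Re\kappa\ge0$ and $\kappa\ne0$ we have
\[
\det\Psi=\Delta_0(\kappa)\,\Xi^{-|W|/2},
\]
where $\Delta_0(\kappa)\ne0$ does not depend on $\theta$ or $\nu$.
In particular, $\Psi$ is invertible for these $\kappa$ and all real $\nu$.
\end{prop}

\begin{proof}
Since $\operatorname{tr}H_\eta=0$, the determinant is independent of $\theta$.
Each $\varrho_j$ is an involution of trace zero. By \eqref{eq:qKZ}, applying $\check s_j$
therefore multiplies $\det\Psi$ by $((\kappa m_j-l_j)/(\kappa m_j+l_j))^{|W|/2}$.

On the other hand, $\check s_j$ multiplies $\Xi$ by $(\kappa m_j+l_j)/(\kappa m_j-l_j)$.
This factor comes from $\Xi_{\gamma_j}$ if $j\ge1$, and from $\Xi_\varphi$ if $j=0$.
For $j\ge1$ the other $\Xi_\gamma$ are permuted.
For $j=0$ and $\gamma\ne\varphi$ we have $(\gamma^\vee,\varphi)\in\{0,1\}$.
In the first case $\Xi_\gamma$ is fixed.
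In the second case $k'_\gamma=0$, so $\Xi_\gamma$ is a constant multiple of
$\Gamma(K_++a)\Gamma(1+K_+-a)$.
It is then exchanged with $\Xi_{-s_\varphi\gamma}$.

Hence $\Delta_0=\Xi^{|W|/2}\det\Psi$ is invariant under $W\ltimes\Z R$.
Fix $\kappa>0$.
Every orbit meets the strip where $\Re l_j(\lambda)\ge0$ for all $j$.
There $0\le\Re a\le1$, so $\Xi$ has no pole. Thus $\Delta_0$ is entire in $\lambda$.

On the strip $\Im\nu$ is bounded. Let $\nu_+$ be the dominant conjugate of $\Re\nu$.
By \eqref{eq:upper} and \eqref{eq:bary},
$|\det\Psi|\le Ce^{\kappa|W|(\rho,\nu_+)/2}$.
By Stirling's formula, $|\Xi|\le C(1+|\nu|)^Ce^{-\kappa(\rho,\nu_+)}$.
So $\Delta_0$ is periodic, entire and of polynomial growth, hence constant in $\lambda$.
By analytic continuation this holds for all $\kappa$.

Now fix $\kappa\ne0$ and take $\nu$ generic.
The weights of $X$ on the solution space are distinct and form one $W$-orbit.
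Bernstein's intertwiners are invertible at a generic weight, so the solution space is an
irreducible $\HH$-module.
By \eqref{eq:factor} and Lemma \ref{lem:mono}(3), the $\psi_u$ span the submodule generated
by $\psi\ne0$. Hence $\Delta_0(\kappa)\ne0$.

Finally, let $\nu$ be real.
Each argument of a Gamma function in $\Xi$ is a non-negative constant plus $\kappa z$,
with $\Re z>0$. So it is not a pole.
\end{proof}

\subsection{Restriction to the faces}

Let $F$ be an open face of $A$, possibly $A$ itself.
Let $W_F$ be the group generated by the reflections in the walls containing $F$, and let
$M^F\subset M$ be its fixed space.
Let $\delta_F$ be the product, over these walls $(\gamma,\theta)=m$, of
$|(\gamma,\theta)-m|$ raised to the weight of the wall. Set
\[
B_F=\{u\in B\mid suw_0<uw_0\ \text{for all simple }s\in W_F\}.
\]
If $\eta$ is parallel to $F$, the singular terms drop out of \eqref{eq:H}.
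For $\theta\in F$, the operators $H_\eta$ and $\varrho_j$ then preserve $M^F$.

\begin{prop}\label{prop:face}
We have $|B_F|=\dim M^F$.
For $u\in B_F$ the function $\delta_F^{-\kappa}\psi_u$ extends holomorphically to a
neighbourhood of $F$.
Its restriction $\psi^F_u$ takes values in $M^F$. It satisfies \eqref{eq:KZ} for $\eta$
parallel to $F$, as well as \eqref{eq:qKZ} and \eqref{eq:type}.

Let $\nu$ be real. The matrix $\Psi^F=(\psi_u^F)_{u\in B_F}$ is invertible for
$\Re\kappa\ge0$, $\kappa\ne0$. On $i\R$ it satisfies $(\Psi^F)^*\Psi^F=J^F$, where
$J^F=(J_{uu'})_{u,u'\in B_F}$.
\end{prop}

\begin{proof}
Let $a_s$ be the affine root that is positive on $A$ and vanishes on the wall of $s$.
The function $a_s\circ u$ vanishes on a wall of the dominant alcove $u^{-1}A$.
So it is negative on $w_0A$ exactly when its linear part is a positive root.
Thus $suw_0<uw_0$ if and only if $\bar u^{-1}$ sends the linear part of $a_s$ into $R_+$.
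This gives $|B_F|=|W|/|W_F|=\dim M^F$.

For $u\in B_F$ we have $T_s\psi_u=v^{k(s)}\psi_u$ for the simple $s\in W_F$.
Hence $\delta_F^{-\kappa}\psi_u$ is single-valued and $W_F$-equivariant near $F$, off the
walls. For $\kappa\in i\R\setminus\{0\}$ it is holomorphic at generic points of the walls,
by the proof of Lemma \ref{lem:mono}. By Hartogs' theorem it is holomorphic near $F$.
This persists for all $\kappa$ by analytic continuation.
The equations and the Gram matrix pass to the limit.
The estimate \eqref{eq:type} follows by taking the mean value on a small circle that avoids
the walls.

Suppose that a linear combination of the $\delta_F^{-\kappa}\psi_u$ vanishes at a point of
$F$. Along a ray from that point into $A$, it satisfies an equation whose singular part is
$\kappa r^{-1}$ times a positive combination of the $s_\gamma-1$.
As in Lemma \ref{lem:growth}, it vanishes identically.
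So the combination is trivial by Proposition \ref{prop:det}.
\end{proof}

\section{Borel summation}\label{sec:Borel}

\subsection{The main theorem}

A function has the \emph{Gevrey expansion} $\sum_jb_j\kappa^{-j}$ in a sector at infinity
if, on each closed subsector, the remainder after $m$ terms is at most
$C^{m+1}m!\,|\kappa|^{-m}$.
If the opening exceeds $\pi$, then by Watson's theorem the series is Borel summable in the
bisecting direction and the function is its sum \cite{Ba}.

\begin{thm}\label{thm:main}
Let $F$ be a face of $A$, let $\theta\in F$ and let $\nu\in\fa$.
There are $\varepsilon>0$, real numbers $S_u$ and vectors $b_{u,j}\in M^F$
$(u\in B_F,\ j\ge0)$ with the following properties.

{\rm(1)} In the sector $|\arg\kappa|<\pi/2+\varepsilon$ we have the Gevrey expansion
\begin{align}\label{eq:main}
e^{-\kappa S_u}\psi^F_u\sim\sum_{j\ge0}b_{u,j}\kappa^{-j}.
\end{align}
Thus $\psi_u^F$ is the Borel sum of $e^{\kappa S_u}\sum_jb_{u,j}\kappa^{-j}$ in the
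direction $\kappa>0$.

{\rm(2)} These series are formal solutions of \eqref{eq:KZ} on $F$.
The $b_{u,0}$ form an orthonormal basis of $M^F$.
They are eigenvectors of all $Q_\mu^\infty$, and
$H_\eta b_{u,0}=(\partial_\eta S_u)b_{u,0}$ for $\eta$ parallel to $F$.

{\rm(3)} The series are also Borel summable in the direction $\kappa<0$.
Near both halves of the imaginary axis, the matrix $\Psi^F_-$ of these sums satisfies
$\Psi^F=\Psi^F_-J^F$, with $J$ given by \eqref{eq:J}.

{\rm(4)} For $F=A$, fixed $\theta$ and dominant $\nu$, we have
$S_u=(u^{-1}\theta,\nu)+O(\log(2+|\nu|))$.
\end{thm}

By Lemma \ref{lem:simple}, a formal solution \eqref{eq:formal} on $A$ is determined by its
leading eigenline, up to a scalar factor independent of $\theta$.
So the theorem accounts for all Bethe ansatz solutions on $A$, and (4) determines their
labelling by $B$.

We use two classical facts.
For a function $f$ on the half plane $\Re\kappa\ge0$, put
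\[
\sigma(f)=\limsup_{\kappa\to+\infty}\kappa^{-1}\log\|f(\kappa)\|.
\]

\begin{lem}[Phragm\'en--Lindel\"of, {\cite[Chapter 6]{Bo}}]\label{lem:PL}
Let $f$ be holomorphic and of exponential type on $\Re\kappa\ge0$, with $\|f\|\le m$ on
$i\R$. Then $\|f(\kappa)\|\le me^{\sigma(f)\Re\kappa}$.
Suppose moreover that $f$ is scalar, has finitely many zeros, and is bounded away from zero
on $i\R$ near infinity. Then $\log|f|=\sigma(f)\Re\kappa+O(1)$ for large $|\kappa|$.
\end{lem}

\begin{lem}[Ramis--Sibuya, {\cite[\S6.4]{Si}}]\label{lem:RS}
Let $f_+$ and $f_-$ be bounded and holomorphic on two open sectors that cover a punctured
neighbourhood of infinity.
If $f_+-f_-=O(e^{-d|\kappa|})$ on the overlaps for some $d>0$, then $f_+$ and $f_-$ have a
common Gevrey expansion.
\end{lem}

\subsection{Continuation in the parameters}

Fix $F$ and omit it from the notation.
For real $(\theta,\nu)$, Propositions \ref{prop:gram} and \ref{prop:face} allow us to apply
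Lemma \ref{lem:PL} to $\det\Psi$.
Hence $\Psi^{-1}$ is of exponential type on $\Re\kappa\ge0$, apart from a possible pole at
$\kappa=0$.

For $\Re\kappa\le0$, $\kappa\ne0$, set
\[
\Psi_-(\kappa;\theta,\nu)=\bigl(\Psi(-\bar\kappa;\bar\theta,\bar\nu)^*\bigr)^{-1}.
\]
Then $\Psi=\Psi_-J$ on the imaginary axis.
Let $E_u$ be the diagonal matrix unit with index $u$, and put
\[
\Pi_u=\Psi E_u\Psi^{-1},\qquad\Pi_u^-=\Psi_-E_u\Psi_-^{-1}.
\]
For real parameters, $\Pi_u^-(\kappa)=\Pi_u(-\bar\kappa)^*$.

We call a point of $F\times\fa$ \emph{good} if every $\Pi_u$ is bounded as
$\kappa\to+\infty$.
Applying Lemma \ref{lem:PL} to $(\kappa/(1+\kappa))^m\Pi_u$ with $m$ large, we see that at a
good point $\Pi_u$ and $\Pi^-_u$ are bounded on their half planes for $|\kappa|\ge1$.

\begin{prop}\label{prop:cont}
If the good points contain a non-empty open subset of $F\times\fa$, then every point is
good. In that case $\Pi_u$ has an asymptotic expansion in $\kappa^{-1}$ as
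$\kappa\to+\infty$, uniformly on a complex neighbourhood of each point.
\end{prop}

\begin{proof}
Let $\zeta\in i\R$ and let $\theta$ be real.
As a function of $\nu$, the matrix $\Psi(\zeta)$ is entire of exponential type at most
$C|\zeta|$.
For real $\nu$ it is bounded independently of $\zeta$, by Proposition \ref{prop:gram}.
Apply Lemma \ref{lem:PL} in $\nu$, and then Gronwall's inequality in $\theta$.
Near any real point this gives
\[
\|\Psi(\zeta)\|\le C\exp\bigl(C|\zeta|(|\Im\theta|+|\Im\nu|)\bigr).
\]
The same bound holds for $\Psi^{-1}=J^{-1}\Psi_-^{-1}$ when $|\zeta|$ is large.
On the axis,
\[
\Pi_u^--\Pi_u=\Psi\,(J^{-1}E_uJ-E_u)\,\Psi^{-1}.
\]
By \eqref{eq:Jest} this jump is $O(e^{-d|\zeta|/2})$, uniformly on a small complex
neighbourhood of the point.

For $\kappa>1$ define
\[
I(\kappa)=\frac1{2\pi i}\int_{\zeta\in i\R,\ |\zeta|\ge1}
\frac{\Pi_u^-(\zeta)-\Pi_u(\zeta)}{\zeta-\kappa}\,d\zeta
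-\frac1{2\pi i}\oint_{|\zeta|=1}\frac{\Pi^\bullet_u(\zeta)}{\zeta-\kappa}\,d\zeta .
\]
The axis is oriented upward. On the circle, $\Pi_u^\bullet$ is $\Pi_u$ on the right half and
$\Pi_u^-$ on the left half.
By the estimate above, $I(\kappa)$ is real-analytic on $F\times\fa$.
It has an expansion in negative powers of $\kappa$ as $\kappa\to+\infty$, uniformly on a
complex neighbourhood of each point.

At a good point, apply Cauchy's theorem in both half planes with the kernel
$(\zeta-\kappa)^{-1}-(\zeta-2)^{-1}=O(\zeta^{-2})$. This gives
\begin{align}\label{eq:Cauchy}
\Pi_u(\kappa)=\Pi_u(2)-I(2)+I(\kappa)\qquad(\kappa>1).
\end{align}
For each $\kappa$, both sides are real-analytic on the connected set $F\times\fa$.
So \eqref{eq:Cauchy} holds at every point, and on a complex neighbourhood of it.
Both claims follow.
\end{proof}

\subsection{Large spectral parameter}

\begin{prop}\label{prop:large}
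The good points of $A\times\fa$ contain a non-empty open set.
\end{prop}

\begin{proof}
For $p>0$, real $q$ and a constant $c_0\ge0$, Stirling's formula gives
\begin{align*}
\lim_{\kappa\to+\infty}\frac1\kappa\log
\Bigl|\frac{\Gamma(c_0+\kappa(p+iq))}{\Gamma(c_0+\kappa p)}\Bigr|
&=p\log\Bigl|1+\frac{iq}p\Bigr|-q\arctan\frac qp\\
&=-\frac{\pi|q|}2+O(\log(2+|q|)).
\end{align*}
Let $\nu$ be dominant.
Comparing $\nu$ with $0$ in Proposition \ref{prop:det}, we get
\begin{align}\label{eq:sigmadet}
\sigma(\det\Psi)=\frac{|W|}2(\rho,\nu)+O(\log(2+|\nu|)).
\end{align}
By Lemma \ref{lem:PL}, the upper limit on the left is a limit.
By \eqref{eq:upper}, $\sigma(\psi_u)\le(u^{-1}\theta,\nu)+C$.
Cramer's rule, \eqref{eq:bary} and \eqref{eq:sigmadet} now show that the $u$-th row of
$\Psi^{-1}$ has growth rate at most $-(u^{-1}\theta,\nu)+C\log(2+|\nu|)$. Hence
\begin{align}\label{eq:log}
\sigma(\Pi_u)\le C\log(2+|\nu|),
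\end{align}
uniformly for $\theta$ in compact subsets of $A$.

Choose $\eta\in\fa$ and an open cone of dominant $\nu$ on which
$|(\eta,w\nu-w'\nu)|\ge\epsilon|\nu|$ for $w\ne w'$, with $\epsilon>0$.
Let $\theta$ lie in a small ball in $A$. Choose $r_0>0$ so that the segments
$\theta+r\eta$, $|r|\le r_0$, stay in a compact subset of $A$.
On them $H_\eta=\operatorname{diag}((\eta,w\nu))+O(1)$.
So for large $\nu$ its eigenvalues are real and differ by at least $\epsilon|\nu|/2$.

By the classical WKB theorem \cite{BL}, the equation on such a segment has a fundamental
matrix $U(r,\kappa)e^{\kappa\Lambda(r)}$, with $U^{\pm1}$ bounded as $\kappa\to+\infty$.
Here $\Lambda(0)=0$, and $\Lambda'$ is the diagonal matrix of the eigenvalues. Thus
\[
\Pi_u(\theta+r\eta)=Ue^{\kappa\Lambda}\,Z\,e^{-\kappa\Lambda}U^{-1},
\]
where $Z=Z(\kappa)$ is an idempotent independent of $r$.

For $a\ne b$ we have $\Lambda_a-\Lambda_b\ge\epsilon r_0|\nu|/2$ at one of the two endpoints
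$r=\pm r_0$. Using \eqref{eq:log} at that endpoint gives
\[
\sigma(Z_{ab})\le C\log(2+|\nu|)-\epsilon r_0|\nu|/2,
\]
which is negative for large $\nu$.
So the off-diagonal entries of $Z$ tend to zero.
Since $Z_{aa}-Z_{aa}^2=\sum_{b\ne a}Z_{ab}Z_{ba}$, the diagonal entries are bounded.
Hence $\Pi_u(\theta)$ is bounded.
\end{proof}

\begin{prop}\label{prop:allgood}
For every face $F$, all points of $F\times\fa$ are good.
\end{prop}

\begin{proof}
For $F=A$ this follows from Propositions \ref{prop:cont} and \ref{prop:large}.
Fix $\nu$, and let $m$ be the order of $\det\Psi$ at $\kappa=0$.
On the imaginary axis, $\|\Pi_u\|^2\le\|J\|\,\|J^{-1}\|$.
So $(\kappa/(1+\kappa))^m\Pi_u$ is bounded there independently of $\theta\in A$.
By Lemma \ref{lem:PL} the same bound holds in the right half plane.

Let $\theta_0\in F$, $u\in B_F$ and $b\in M^F$.
Take the combination $f$ of the $\psi_{u'}$, $u'\in B_F$, such that
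$\delta_F^{-\kappa}f$ has the value $b$ at $\theta_0$. Then
\[
\Pi_u^F(\theta_0)\,b=\lim_{\theta\to\theta_0}\Pi_u(\theta)\,
\delta_F(\theta)^{-\kappa}f(\theta).
\]
Hence the bound passes to $\Pi_u^F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We again omit $F$.
By Lemma \ref{lem:PL}, the matrices $\Psi^{\pm1}$ and $\Psi_-^{\pm1}$ are
$O(e^{C|\Re\kappa|})$ on their half planes for $|\kappa|\ge1$.
By \eqref{eq:Jest}, the relation $\Psi=\Psi_-J$ continues $\Psi$ and $\Psi_-$ to narrow
sectors around both halves of the imaginary axis.
If the sectors are narrow enough, $\Psi-\Psi_-$ and $\Pi_u-\Pi_u^-$ are exponentially small
on them.

By Proposition \ref{prop:allgood} and Lemma \ref{lem:RS}, $\Pi_u$ tends to a limit $P_u$
uniformly on $\Re\kappa\ge0$.
It is a projector of rank one. It is self-adjoint, since $\Pi_u^-$ has the same limit.

Let $b$ be a unit vector in the range of $P_u$.
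From $\psi_u=\Pi_u\psi_u$ we get $|\langle b,\psi_u\rangle|=(1+o(1))\|\psi_u\|$.
So $\langle b,\psi_u\rangle$ has finitely many zeros in the closed half plane, and its
modulus tends to $1$ on the imaginary axis.
Put $S_u=\sigma(\psi_u)$. Lemma \ref{lem:PL} gives
\[
\log\|\psi_u\|=S_u\Re\kappa+O(1)\qquad(|\kappa|\to\infty).
\]

The norm of $\Pi_u$ is the product of $\|\psi_u\|$ and the norm of the $u$-th row of
$\Psi^{-1}$. Hence that row is $O(e^{-S_u\Re\kappa})$.
Equivalently, the $u$-th column $\psi_u^-$ of $\Psi_-$ is $O(e^{S_u\Re\kappa})$ on the left
half plane.
So $e^{-\kappa S_u}\psi_u$ and $e^{-\kappa S_u}\psi_u^-$ are bounded on their half planes.
After narrowing the sectors again, their difference is exponentially small there.
Lemma \ref{lem:RS} proves (1) and (3).

We turn to (2). The $b_{u,0}$ are orthonormal because $J\to1$ on the axis. We have
\[
\psi_u=\frac{\langle b,\psi_u\rangle}{\langle b,\Pi_ub\rangle}\,\Pi_ub,\qquad
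\partial_\eta\log\langle b,\psi_u\rangle
=\kappa\,\frac{\langle b,H_\eta\Pi_ub\rangle}{\langle b,\Pi_ub\rangle}.
\]
Integrate the second formula from $\theta$ and use Proposition \ref{prop:cont}.
This shows that \eqref{eq:main} holds for $\kappa\to+\infty$ uniformly on a complex
neighbourhood of $\theta$.
So it can be differentiated term by term, and the series is a formal solution.
The leading order of \eqref{eq:KZ} is the stated eigenvalue equation.

The qKZ equation gives $\Pi_u(\nu+2\pi i\mu/\kappa)\,Q_\mu=Q_\mu\,\Pi_u(\nu)$.
Let $\kappa\to+\infty$. By the uniformity in Proposition \ref{prop:cont}, $P_u$ commutes
with $Q_\mu^\infty$. This proves (2).

Finally, $S_u\le(u^{-1}\theta,\nu)+C$ by \eqref{eq:upper}, and
$\sum_uS_u\ge\sigma(\det\Psi)$. So (4) follows from \eqref{eq:bary} and
\eqref{eq:sigmadet}.
\end{proof}

\begin{rem}\label{rem:geom}
Suppose that the $k_\gamma$ are equal and $k'=0$.
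Up to a gauge transformation, \eqref{eq:KZ} is then the equivariant quantum connection of
the cotangent bundle of a flag variety \cite{BMO}.
The module $\HH C_{w_0}$ is an equivariant $K$-group of that flag variety, and its
Kazhdan--Lusztig basis is related to modular representations in \cite{L2,BM}.
Theorem \ref{thm:main} thus matches the idempotents of quantum cohomology with a canonical
basis in $K$-theory, and the Stokes matrix with a pairing of that basis.
This is the sense in which it is an analogue of the conjectures in \cite{D,GGI}.
We have not compared our normalization with the Gamma class.
\end{rem}

\section{The boundary rational qKZ equation}\label{sec:boundary}

We recall the operators in \eqref{eq:T} from \cite{Ta}.
Let $V=\C^{2N}$ have the basis $v_a,v_{\bar a}$ $(1\le a\le N)$, with matrix units $e_{ab}$.
The operator $Q_m$ is a product of matrices
\[
\frac{z+k\mathsf P}{z+k},\qquad\frac{zT(x)+\beta}{z+\beta},\qquad
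\frac{zT(1,\dots,1)+\alpha}{z+\alpha},
\]
with arguments $z$ linear in $y$ and $c$.
Here $\mathsf P$ is the transposition, $T(x)v_a=x_a^{-1}v_{\bar a}$ and
$T(x)v_{\bar a}=x_av_a$.
Further, $L_a=\sum_jI_a(y_j)^{(j)}+\sum_{i<j}M_a^{(i,j)}$, where
\begin{align*}
I_a(z)&=z(e_{aa}-e_{\bar a\bar a})+2\frac{\alpha+\beta x_a}{x_a^2-1}e_{\bar aa}
+2\frac{\alpha+\beta x_a^{-1}}{1-x_a^{-2}}e_{a\bar a},\\
M_a&=k\sum_{b\ne a}\frac{x_aZ^0_{ab}+x_bZ^0_{ba}}{x_a-x_b}
+k\sum_{b=1}^N\frac{x_ax_bZ^+_{ab}+Z^-_{ab}}{x_ax_b-1},
\end{align*}
and
\begin{align*}
Z^0_{ab}&=e_{ab}\otimes(e_{ba}+e_{\bar b\bar a})
+e_{\bar b\bar a}\otimes(e_{ab}+e_{\bar a\bar b}),\\
Z^+_{ab}&=e_{a\bar b}\otimes(e_{b\bar a}+e_{\bar ba})
+e_{b\bar a}\otimes(e_{a\bar b}+e_{\bar ab}),\\
Z^-_{ab}&=e_{\bar ab}\otimes(e_{b\bar a}+e_{\bar ba})
+e_{\bar ba}\otimes(e_{a\bar b}+e_{\bar ab}).
\end{align*}
For $\mathbf n=(n_1,\dots,n_N)$ with sum $n$, let $\mathcal V_{\mathbf n}\subset V^{\otimes n}$
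be spanned by the basis tensors that have $n_a$ factors equal to $v_a$ or $v_{\bar a}$.
The system preserves each $\mathcal V_{\mathbf n}$.

Assume $k>0$ and $\alpha\ge\beta>0$. Take $R=B_n$, with long roots
$\pm\epsilon_i\pm\epsilon_j$ and short roots $\pm\epsilon_i$, and set
\[
k_{\rm long}=k,\qquad k_{\rm short}=\alpha+\beta,\qquad k'_{\rm short}=\alpha-\beta,
\]
\[
\kappa=-1/c,\qquad \nu=2\pi iy,\qquad x_a=e^{2\pi i\theta_a}.
\]

First let $N=n$, and identify $M$ with $\mathcal V_{(1,\dots,1)}$ by
$e_w\mapsto w(v_1\otimes\cdots\otimes v_n)$. By \cite[\S4.6]{Ta},
\[
L_i=Y_{\epsilon_i}+\sum_{\gamma\in R_+}(\gamma,\epsilon_i)
\Bigl(\frac{k_\gamma}{x^\gamma-1}-\frac{k'_\gamma}{x^\gamma+1}\Bigr)s_\gamma,
\]
with $Y$ as in \eqref{eq:y}. Hence $2\pi iL_i=H_{\epsilon_i}$.
The elementary factors in \cite[\S4.4]{Ta} are the inverses of the matrices in
\eqref{eq:qKZ}, so $Q_m=Q_{\epsilon_m}$.
On this subspace, therefore, \eqref{eq:T} is the system of Section \ref{sec:system}.

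Now let $N$ and $\mathbf n$ be arbitrary.
Divide $\{1,\dots,n\}$ into consecutive blocks of sizes $n_1,\dots,n_N$, and let $a(i)$ be
the block containing $i$.
For $\frac12>\theta_1>\dots>\theta_N>0$, the point $(\theta_{a(i)})_{i=1}^n$ lies in a face
$F$ of $A$, with $W_F=S_{n_1}\times\dots\times S_{n_N}$.
Define $p\colon\C^{2n}\to V$ by $v_i\mapsto v_{a(i)}$ and
$v_{\bar i}\mapsto v_{\overline{a(i)}}$.
Then $p^{\otimes n}$ maps $M^F$ isomorphically onto $\mathcal V_{\mathbf n}$.

\begin{thm}\label{thm:boundary}
Let $k>0$ and $\alpha\ge\beta>0$, and let $N,n,\mathbf n$ be arbitrary.
For $\Re c\le0$, $c\ne0$, the functions
\[
f_u=p^{\otimes n}\psi_u^F\qquad(u\in B_F)
\]
solve \eqref{eq:T} and are entire in $y$.
Their values form a basis of $\mathcal V_{\mathbf n}$ for every $y\in i\R^n$.
Every meromorphic solution with values in $\mathcal V_{\mathbf n}$ is a combination of them
whose coefficients are $c$-periodic functions of $y$.

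For $y\in i\R^n$ the $f_u$ are the Borel sums, in the direction $c<0$, of Bethe ansatz
solutions. The leading terms form an orthogonal basis of $\mathcal V_{\mathbf n}$ consisting
of joint eigenvectors of the $L_a$ and the $Q_m|_{c=0}$. The Stokes matrix is $J^F$.
\end{thm}

\begin{proof}
On $F$ the map $p$ intertwines the operators $T(x)$, and likewise the operators
$T(1,\dots,1)$. So $p^{\otimes n}$ intertwines the $Q_m$. We claim that on $M$
\begin{align}\label{eq:fold}
p^{\otimes n}\sum_{a(i)=a}L_i=L_a\,p^{\otimes n}.
\end{align}
This is clear for the terms $I_a$.
In the sum on the left, the terms $Z^0_{il}$ with $i,l$ in the same block cancel in pairs.
So the sum is regular on $F$.

Any two factors of a basis tensor of $M$ have different indices, so the $Z^\pm_{ii}$ act by
zero. On a product of two such factors the definitions give
\[
p^{\otimes2}\sum_{a(i)=a,\ a(l)=b,\ i\ne l}Z_{il}=Z_{ab}\,p^{\otimes2}.
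\]
This holds for $Z=Z^\pm$ and all $a,b$, and for $Z=Z^0$ and $a\ne b$.
These identities prove \eqref{eq:fold}.

On $F$ we have $\partial/\partial\theta_a=\partial_\eta$ with
$\eta=\sum_{a(i)=a}\epsilon_i$.
So Proposition \ref{prop:face} shows that the $f_u$ solve \eqref{eq:T} and form a basis.
Expand any other solution in this basis.
The differential equations make the coefficients independent of $x$, and the difference
equations make them periodic in $y$.

The remaining assertions are Theorem \ref{thm:main}, since $p^{\otimes n}$ is a multiple of
an isometry on $M^F$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} W. Balser, \emph{Formal power series and linear systems of meromorphic ordinary
differential equations}, Springer, 2000.

\bibitem{BM} R. Bezrukavnikov and I. Mirkovi\'c, Representations of semisimple Lie algebras
in prime characteristic and the noncommutative Springer resolution, Ann. of Math.
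\textbf{178} (2013).

\bibitem{BL} G. D. Birkhoff and R. E. Langer, The boundary problems and developments
associated with a system of ordinary linear differential equations of the first order,
Proc. Amer. Acad. Arts Sci. \textbf{58} (1923).

\bibitem{Bl} J. Blasiak, A factorization theorem for affine Kazhdan--Lusztig basis elements,
preprint, 2009.

\bibitem{Bo} R. P. Boas, \emph{Entire functions}, Academic Press, 1954.

\bibitem{BMO} A. Braverman, D. Maulik and A. Okounkov, Quantum cohomology of the Springer
resolution, Adv. Math. \textbf{227} (2011).

\bibitem{C1} I. Cherednik, Intertwining operators of double affine Hecke algebras,
Selecta Math. \textbf{3} (1997).

\bibitem{C2} I. Cherednik, \emph{Double affine Hecke algebras}, Cambridge Univ. Press, 2005.

\bibitem{CV} G. Cotti and A. Varchenko, Equivariant quantum differential equation and qKZ
equations for a projective space: Stokes bases as exceptional collections, Stokes matrices
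as Gram matrices, and B-theorem, arXiv:1909.06582.

\bibitem{D} B. Dubrovin, Geometry and analytic theory of Frobenius manifolds,
Proc. ICM Berlin, Vol. II, 1998.

\bibitem{FKV} I. Frenkel, A. Kirillov Jr. and A. Varchenko, Canonical basis and homology of
local systems, Internat. Math. Res. Notices (1997).

\bibitem{GGI} S. Galkin, V. Golyshev and H. Iritani, Gamma classes and quantum cohomology of
Fano manifolds: Gamma conjectures, Duke Math. J. \textbf{165} (2016).

\bibitem{Gu} J. Guilhot, Cellularity of the lowest two-sided ideal of an affine Hecke
algebra, Adv. Math. \textbf{255} (2014).

\bibitem{HKRW} I. Halacheva, J. Kamnitzer, L. Rybnikov and A. Weekes, Crystals and monodromy
of Bethe vectors, Duke Math. J. \textbf{169} (2020).

\bibitem{Kn} F. Knop, On the Kazhdan--Lusztig basis of a spherical Hecke algebra,
Represent. Theory \textbf{9} (2005).

\bibitem{KR} C. Kriloff and A. Ram, Representations of graded Hecke algebras,
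Represent. Theory \textbf{6} (2002).

\bibitem{L1} G. Lusztig, Singularities, character formulas, and a $q$-analog of weight
multiplicities, Ast\'erisque \textbf{101--102} (1983).

\bibitem{L2} G. Lusztig, Bases in equivariant $K$-theory, Represent. Theory \textbf{2} (1998).

\bibitem{L3} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monogr. Ser. 18,
Amer. Math. Soc., 2003.

\bibitem{MTV} E. Mukhin, V. Tarasov and A. Varchenko, Schubert calculus and representations
of the general linear group, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{O1} E. M. Opdam, Harmonic analysis for certain representations of graded Hecke
algebras, Acta Math. \textbf{175} (1995).

\bibitem{O2} E. M. Opdam, \emph{Lecture notes on Dunkl operators for real and complex
reflection groups}, MSJ Memoirs 8, 2000.

\bibitem{RSV} N. Reshetikhin, J. Stokman and B. Vlaar, Integral solutions to boundary quantum
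Knizhnik--Zamolodchikov equations, arXiv:1602.08457.

\bibitem{RV} N. Reshetikhin and A. Varchenko, Quasiclassical asymptotics of solutions to the
KZ equations, in \emph{Geometry, topology, and physics}, Int. Press, 1995.

\bibitem{Si} Y. Sibuya, \emph{Linear differential equations in the complex domain: problems
of analytic continuation}, Amer. Math. Soc., 1990.

\bibitem{Ta} Y. Takeyama, Differential equations compatible with boundary rational qKZ
equation, arXiv preprint, August 2009.

\bibitem{TV} V. Tarasov and A. Varchenko, Asymptotic solutions to the quantized
Knizhnik--Zamolodchikov equation and Bethe vectors, Amer. Math. Soc. Transl. Ser. 2
\textbf{174} (1996).

\bibitem{V} A. Varchenko, Asymptotic solutions to the Knizhnik--Zamolodchikov equation and
crystal base, Comm. Math. Phys. \textbf{171} (1995).

\bibitem{Xi} N. Xi, The based ring of the lowest two-sided cell of an affine Weyl group,
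J. Algebra \textbf{134} (1990).

\bibitem{Xie} X. Xie, The based ring of the lowest generalized two-sided cell of an extended
affine Weyl group, J. Algebra \textbf{477} (2017).

\bibitem{Xu} X. Xu, Representations of quantum groups arising from the Stokes phenomenon,
arXiv:2012.15673.

\end{thebibliography}

\end{document}
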